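\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\one}{\langle 1\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Pythagoras numbers of rational function fields]{Pythagoras numbers of rational function fields and two-dimensional power series rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
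We show that every integer $m\geq 2$ is the Pythagoras number of a rational function field $K(X)$, and at the same time of the power series ring $K[[x,y]]$, for a suitable real field $K$. If $m$ is not of the form $2^n$ or $2^n+1$, one can also arrange that these two numbers are $m$ and $m+1$. The main tool is an analogue of the Cassels--Pfister subform theorem for representations of a polynomial by a Pfister neighbour.
\end{abstract}

\maketitle

\section{Motivation}

The Pythagoras number $p(K)$ of a field or ring $K$ is the least $m$ such that every sum of squares in $K$ is a sum of $m$ squares. For a nonreal field it has the form $2^n$ or $2^n+1$, by Pfister's theorem on the level. For real fields there is no restriction: Hoffmann \cite{Ho99} showed that every positive integer occurs.

Now let $K$ be real and adjoin a variable. Cassels \cite{Ca} proved that $p(K(X))\geq p(K)+1$, and Pfister proved that
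\begin{equation}\label{eq:pfister}
p(K(X))\leq 2^{n+1}\quad\Longleftrightarrow\quad\text{all finite nonreal extensions of $K$ have level $\leq 2^n$},
\end{equation}
see \cite[XI.5.9]{Lam}. This places $p(K(X))$ between consecutive powers of two, but does not say where. The same difficulty governs complete regular local rings of dimension two, since by \cite[Cor.~6.9]{BGV} and \cite[Thm.~3.4]{Hu}
\begin{equation}\label{eq:sup}
p(K[[x,y]])=p(K((x,y)))=p(K((t))(X))=\sup_{L/K\text{ finite}}p(L(X)).
\end{equation}
Two questions arise.
\begin{enumerate}
\item Which integers occur as $p(K(X))$, and which as $p(K[[x,y]])$?
\item For which values of $p(K(X))$ can these two numbers differ?
\end{enumerate}
Both numbers are at least $2$. To our knowledge, every value determined in the literature has the form $2^n$ or $2^n+1$. We answer the first question completely.

\begin{theorem}\label{thm:main}
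(Main Theorem) For every integer $m\geq 2$ there is a uniquely ordered field $K$ with $p(K)=m-1$ and
\[
p(K(X))=p(K((t))(X))=p(K((x,y)))=p(K[[x,y]])=m.
\]
\end{theorem}

We obtain $K$ by adjoining generic solutions of equations $g_1^2+\dots+g_m^2=f$ in polynomials $g_i$, for all positive polynomials $f$. One must show that this does not shorten sums of squares more than intended. For constant $f$ the equation defines a quadric, and the theory of function fields of quadrics applies. In general it defines an intersection of $\deg f+1$ quadrics, and $\deg f$ is unbounded. The following result takes the place of that theory.

\begin{theorem}\label{thm:introtool}
Let $\pi=\varphi\perp\psi$ be an anisotropic Pfister form of dimension $2s$ over a field $F$ of characteristic zero, with $\dim\varphi\geq s+2$. Let $f$ be a non-zero binary form of degree $2N$, where $N\geq 2s$ is a power of two. Let $V$ be the variety of solutions of $\varphi(g)=f$ in binary forms of degree $N$ without common zero. If the quadric bundle $\psi(y)+fz^2=0$ over $\PP^1$ has no closed point of odd degree, then $\pi$ is anisotropic over $F(V)$.
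\end{theorem}

The proof is in \S\ref{sec:appendix}. We express cycles on the variety of global solutions through solutions on finite subschemes of $\PP^1$. An excess intersection argument then shows that only subschemes of length one contribute.\medskip

\textit{An application:} Becher, Grimm and Van Geel conjectured that $p(L(X))\leq p(K(X))$ for finite extensions $L/K$, or equivalently that the numbers in \eqref{eq:sup} always equal $p(K(X))$ \cite[Conj.~4.15 and 4.16]{BGV}. Both forms are listed as open in \cite{BDGMZ}. By \eqref{eq:pfister} they hold when $p(K(X))$ is a power of two. Our method shows that they fail at every value other than $2^n$ and possibly $2^n+1$.

\begin{theorem}\label{thm:jump}
Suppose $m\geq 6$ is not of the form $2^n$ or $2^n+1$. Then there is a uniquely ordered field $K$ such that, for $L=K(\sqrt2)$,
\[
p(K(X))=p(L)=m\qquad\text{and}\qquad p(L(X))=p(K[[x,y]])=m+1.
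\]
\end{theorem}

\textit{History:} Cassels, Ellison and Pfister \cite{CEP} showed that $p(\mathbf R(Y)(X))=4$, and Pourchet \cite{Po} that $p(\QQ(X))=5$. Choi, Dai, Lam and Reznick \cite{CDLR} related $K[[x,y]]$ to $K((t))(X)$ by Weierstrass preparation, which is the starting point for \eqref{eq:sup}. Prescribing a field invariant by a tower of generic extensions is the method of Merkurjev's work on the $u$-invariant \cite{Me} and of Hoffmann's theorem. We keep that outline. Our main input from the theory of quadrics is the incompressibility theorem of Karpenko and Merkurjev \cite{KM}.

\section{Quadrics and points of odd degree}\label{sec:quadrics}

All fields have characteristic zero. We write $d\one$ for the sum of $d$ squares as a quadratic form. For the basic theory of Pfister forms and real fields we refer to \cite{Lam}.

\subsection{Even schemes}

\begin{definition}
A scheme $Y$ of finite type over $F$ is \emph{even} if all its closed points have even degree. It is \emph{even over} an extension $F'/F$ if $Y_{F'}$ is even.
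\end{definition}

A scheme with a morphism to an even scheme is even. A scheme which is even over some extension of $F$ is even over $F$. A proper even scheme stays even over purely transcendental extensions, by specialization of zero-cycles. By Springer's theorem a projective quadric is even if and only if it is anisotropic.

For an anisotropic projective quadric $Q$, let $i_1(Q)$ be the Witt index of its form over $F(Q)$. If a subform of codimension one stays anisotropic over $F(Q)$, then $i_1(Q)=1$. Anisotropic forms of dimension $2^n+1$ have $i_1=1$ \cite{Ho95}.

\begin{theorem}\label{thm:KM}
(Karpenko, Merkurjev) Let $Q$ be an anisotropic projective quadric of positive dimension over $F$ with $i_1(Q)=1$.
\begin{enumerate}
\item Let $Y$ be a proper $F$-scheme which is even, but not even over $F(Q)$. Then $\dim Y\geq\dim Q$.
\item If moreover $Y$ is integral and $\dim Y=\dim Q$, then $Q$ is isotropic over $F(Y)$.
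\item The degrees of a class $\alpha\in\CH_{\dim Q}(Q\times Q)$ over the two factors are congruent modulo $2$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are the main theorem of \cite{KM}, applied in (1) to the irreducible components of $Y$. For (3) see \cite[Thm.~75.4]{EKM}.

We also use two classical results \cite[IX.1--2]{Lam}. If $X^2+c$ is a sum of $d$ squares in $K(X)$, then $c$ is a sum of $d$ squares in $K$. If $K$ is real and $d\geq2$, then $c$ is even a sum of $d-1$ squares. We call the latter \emph{Cassels' theorem}.

\subsection{Pullback and pushforward}

We follow \cite{Fu}. A morphism $c\colon M\to S$ of smooth varieties has refined pullbacks $c^!$, which take a cycle on an $S$-scheme $Z$ to a class on $Z\times_SM$. They are functorial, and commute with proper pushforward, open restriction and Chern classes. If $Z\subseteq S$ is integral and the scheme $c^{-1}(Z)$ is integral of the expected dimension, then $c^![Z]=[c^{-1}(Z)]$. If $c$ is a closed immersion with normal bundle $\mathcal N$ and $Z\subseteq M$, then $c^![Z]=c_{\rm top}(\mathcal N)\cap[Z]$. See \cite[Chs.~6--8]{Fu}. Flat pullback along an open immersion or an affine bundle is surjective on Chow groups \cite[\S\S1.8--1.9]{Fu}.

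\section{Representations by a Pfister neighbour}\label{sec:V}

\begin{notation}
Let $s\geq2$ be a power of two and $\pi=\varphi\perp\psi$ an anisotropic Pfister form of dimension $2s$ over $F$. Write
\[
m=\dim\varphi=s+k,\qquad j=\dim\psi=s-k,\qquad\text{and assume }2\leq k\leq s.
\]
Let $P$ be the projective quadric of an $(s+1)$-dimensional subform $\varphi_0$ of $\varphi$, and put $E=F(P)$. Thus $\dim P=s-1$ and $i_1(P)=1$.

Let $A$ be an \'etale $F$-algebra of dimension $r\geq1$, and regard $C=\PP^1_A$ as an $F$-scheme. Geometrically it consists of $r$ lines. Let $N\geq2s$ be a power of two, and let $f\in H^0(C,\OO(2N))$ be non-zero on each component. Projective bundles parametrize lines.
\end{notation}

We consider the $F$-schemes
\begin{align*}
V&=\{g\in H^0(C,\OO(N))^m : g\text{ vanishes nowhere},\ \varphi(g)=f\},\\
W&=\{\psi(y)+fz^2=0\}\subseteq\PP(\OO_C^{\,j}\oplus\OO_C(-N)).
\end{align*}
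The following fact comes from the Koszul complex of two general linear combinations.
\begin{itemize}
\item[$(*)$] If $d$ sections of $\OO(a)$ on $\PP^1$ have no common zero and $b\geq a\geq0$, then the induced map $H^0(\OO(b))^d\to H^0(\OO(a+b))$ is surjective.
\end{itemize}
Applied to the differential of $g\mapsto\varphi(g)$, it shows that $V$ is smooth of pure dimension
\[
\dim V=r\bigl(m(N+1)-(2N+1)\bigr).
\]

Over $E$ the form $\pi$ is hyperbolic, so $\varphi_E$ is the sum of $-\psi_E$ and $k$ hyperbolic planes. Fix coordinates over $E$ in which
\begin{equation}\label{eq:coords}
g=(u,u',y),\qquad\varphi(g)=u\cdot u'-\psi(y),
\end{equation}
where $u,u'$ have $k$ components and $y$ has $j$. We stratify $V_E$ by the zeros of $u$.

Let $H_h$ be the Hilbert scheme of effective divisors $D$ of degree $h$ on $C$. It is smooth and projective of dimension $h$. Define $E$-schemes
\begin{align*}
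I_h&=\{(g,D)\in(V\times H_h)_E : u|_D=0\},\\
Y_h&=\{(D,\bar y) : D\in H_{h,E},\ \bar y\in H^0(D,\OO(N))^j,\ \psi(\bar y)+f|_D=0\}.
\end{align*}
Restricting $y$ to $D$ gives a morphism $I_h\to Y_h$. The images $\Sigma_h$ of $I_h$ in $V_E$ are closed, and $V_E=\Sigma_0\supseteq\Sigma_1\supseteq\cdots$. Let $V_h\subseteq I_h$ be the open part over the complement of $\Sigma_{h+1}$. There $D$ is the full zero scheme of $u$. Hence $V_h\to\Sigma_h\setminus\Sigma_{h+1}$ is finite and bijective with trivial residue field extensions, and so identifies the Chow groups.

\begin{proposition}\label{prop:strata}
\leavevmode
\begin{enumerate}
\item The morphism $V_h\to Y_h$ is a composition of open immersions and affine bundles, of relative dimension $\dim V-h(s-1)$.
\item The subset $\Sigma_{2s-1}$ has codimension at least $s$ in $V_E$.
\item The variety $V$ is geometrically integral, and $V_E$ is $E$-rational.
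\end{enumerate}
\end{proposition}

\begin{proof}
(1) The scheme $V_h$ lies over the open and closed part of $Y_h$ where $D$ has degree at most $N$ on each geometric component of $C$. Given $(D,\bar y)$ in this part, we choose successively:
\begin{itemize}
\item a nowhere vanishing section $u$ of $\OO(N)(-D)^k$, which varies in an open subset of a vector space of dimension $k(r(N+1)-h)$;
\item a lift $y$ of $\bar y$, in an affine space of dimension $j(r(N+1)-h)$;
\item a solution $u'$ of the linear equation $u\cdot u'=f+\psi(y)$ in $H^0(C,\OO(2N)(-D))$. By $(*)$ these form an affine space of dimension $kr(N+1)-r(2N+1)+h$.
\end{itemize}
Finally we impose the open condition that $g$ vanishes nowhere. The dimensions add up to $\dim V-h(k+j-1)$, as required.

(2) We claim that $\dim Y_h\leq h(j+\frac12)$. For $j=0$ the scheme $Y_h$ is finite. For $j\geq1$, diagonalize $\psi$. The divisor $D$ and all but one coordinate of $\bar y$ depend on $hj$ parameters, and they determine the square of the last coordinate. If $a^2=b^2$ in a truncated polynomial ring $\kappa[t]/(t^e)$, then $t^{\lceil e/2\rceil}$ divides $a-b$ or $a+b$. So the last coordinate contributes at most $h/2$, which proves the claim. By (1),
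\[
\dim V-\dim V_h\geq h\bigl(k-\tfrac32\bigr)\geq h/2.
\]
The set $\bigcap_h\Sigma_h$ is the locus where $u$ vanishes identically on a geometric component of $C$. On that component $\psi(y)=-f$. This is impossible for $j=0$, and otherwise leaves at most $(j-1)(N+1)$ parameters for $y$. So this locus has codimension at least $(k+1)(N+1)-(2N+1)\geq N+2$. This gives (2).

(3) The same estimates show that $V_0$ is dense in $V_E$. Since $Y_0$ is a point, (1) applies.
\end{proof}

\begin{lemma}\label{lem:small}
A proper even $F$-scheme of dimension less than $s-1$ is even over $E$ and over $F(V)$.
\end{lemma}

\begin{proof}
It is even over $E$ by Thm.~\ref{thm:KM}(1). It is therefore even over the purely transcendental extension $E(V)$, which contains $F(V)$.
\end{proof}

The case $A=F$ of the next statement is Thm.~\ref{thm:introtool}. We prove it in \S\ref{sec:appendix}.

\begin{theorem}\label{thm:tool}
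If $W$ is even, then $\pi$ is anisotropic over $F(V)$.
\end{theorem}

\begin{remark}
(Comparison with the subform theorem) Suppose $f$ is a non-zero constant and $V$ is the affine quadric $\varphi=f$. If $\pi$ splits over $F(V)$, the Cassels--Pfister subform theorem shows that $\varphi\perp\langle-f\rangle$ is a subform of $\pi$. By Witt cancellation, $\psi\perp\langle f\rangle$ is then isotropic. Thm.~\ref{thm:tool} is the analogue for polynomials.
\end{remark}

\section{Fields with prescribed Pythagoras numbers}\label{sec:fields}

\begin{definition}
Let $K$ be an ordered field with real closure $R$. A \emph{positive pair} $(L,f)$ over $K$ consists of a finite field extension $L/K$ and a squarefree polynomial $f\in L[X]$ of even degree $2e\geq2$, such that $f$ takes only positive values on $R$ under each $K$-embedding $L\to R$.
\end{definition}

Fix $m\geq4$. Let $s$ be the power of two with $s+2\leq m\leq2s+1$, and put
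\[
j=2s-m\geq-1,\qquad\pi=2s\one.
\]
Let $P$ be the quadric of $(s+1)\one$. For $i\geq0$ we homogenize $f$ and define the $K$-scheme
\[
W_i(f)=\{y_1^2+\dots+y_i^2+fz^2=0\}\subseteq\PP(\OO^i\oplus\OO(-e))\quad\text{over }\PP^1_L.
\]
It is proper of dimension $i$. It has no $R$-point, so it is even over every field between $K$ and $R$. We put $W_{-1}(f)=\emptyset$. For a regular extension $K'/K$ and any extension $F/K$, write $FK'$ for the fraction field of $F\otimes_KK'$.

\begin{proposition}\label{prop:step}
For every positive pair $(L,f)$ there is a finitely generated regular extension of ordered fields $K'/K$ with the following properties.
\begin{enumerate}
\item The polynomial $f$ is a sum of $m$ squares in $LK'(X)$.
\item The extension $K'(P)/K(P)$ is purely transcendental.
\item Let $F/K$ be an extension over which $\pi$ is anisotropic and $W_j(f)$ is even. Then $\pi$ is anisotropic over $FK'$.
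\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Even $m$.} Here $j\geq0$ is even, and we will not use that $f$ is squarefree. Choose a power of two $N\geq\max(2s,e)$ and put $\tilde f=(1+X^2)^{N-e}f$. Let $V$ be the variety of \S\ref{sec:V} over $K$ for $A=L$, $\varphi=m\one$ and $\tilde f$. Put $K'=K(V)$. Regularity and (2) follow from Prop.~\ref{prop:strata}.

The variety $V$ has an $R$-point. Indeed, on a factor $R$ of $L\otimes_KR$ we write $\tilde f=q\bar q$, where $q$ has all its roots in the upper half plane, and take the real and imaginary parts of $q$. On a factor $R(\sqrt{-1})$ a solution exists because $V$ is non-empty. As $V$ is smooth, the ordering of $K$ extends to $K'$.

A non-zero sum of two squares is a similarity factor of $d\one$ for even $d$. Taking $d=m$ gives (1). Now let $F$ be as in (3). In an odd degree extension of $F$ the element $1+x^2$ is never zero, since $\pi$ stays anisotropic. Taking $d=j$, we see that a point of $W_j(\tilde f)$ in such an extension gives a point of $W_j(f)$. The fibres at infinity are the same. So $W_j(\tilde f)$ is even over $F$, and (3) follows from Thm.~\ref{thm:tool}.

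\textit{Odd $m$.} Let $B$ be the affine $K$-space attached to $L^2$, of dimension $2r$ with $r=[L:K]$, and let $(\lambda,\mu)$ be its generic point. Order $K_1=K(B)$ so that the coordinates are infinitesimal over $K$. Put
\[
\ell=\lambda X^e+\mu,\qquad f_1=f-\ell^2.
\]
Under each real embedding we have $f\geq\varepsilon(1+X^{2e})$ for some $\varepsilon>0$ in $K$. So $f_1$ is again positive of degree $2e$. Apply the even case to $K_1$, $f_1$ and $m-1$; the value of $s$ does not change. This gives $K'$ with (1) and (2). For (3) it suffices to show that $W_{j+1}(f_1)$ is even over $F(B)$. It is the generic fibre of a proper morphism $\mathcal W\to B_F$, given by the same equation. Put $C=\PP^1_{L\otimes F}$.

If $j=-1$, then $\mathcal W$ is an affine bundle over the double cover $w^2=f$ of $C$, by $w=\ell(x)$. As $f$ is squarefree and non-constant, this cover is integral over each component of $C$. So the generic fibre consists of one reduced point for each factor of $L\otimes F$, and its degree is divisible by $2e$.

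If $j\geq1$, write the equation of $\mathcal W$ as
\[
y_0^2+y_1^2+\dots+y_j^2+(f-\ell^2)z^2=0.
\]
The closed part $z=0$ maps to the quadric of $(j+1)\one$. On the open part $z=1$, put $a=y_0-\ell(x)$ and $b=y_0+\ell(x)$. This part is an affine bundle of rank $2r-1$ over
\[
\{ab+y_1^2+\dots+y_j^2+f=0\}\subseteq\OO_C(e)^{j+2}.
\]
The locus $a=0$ maps to $W_j(f)$. The locus $a\neq0$ in $\mathcal W$ is a tower of affine bundles of total rank $2r-1+j$ over the complement $U$ of the zero section in $\OO_C(e)$. Its group $\CH_{2r}$ is a quotient of $\CH_{1-j}(U)$. This group is zero, since $j\geq1$ and the total space of a line bundle has $\CH_0=0$.

Thus $\CH_{2r}(\mathcal W)$ is generated by subvarieties which map to $W_j(f)$ or to the quadric of $(j+1)\one$. Both are even over $F(B)$, so these subvarieties have even degree over $B_F$. Hence so does the closure of every closed point of the generic fibre.
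\end{proof}

\textit{Towers:} Start with a countable ordered field $K_0$. A countable field has countably many positive pairs, and they remain positive pairs after a regular extension of ordered fields. So we can iterate Prop.~\ref{prop:step} to get a chain $K_0\subseteq K_1\subseteq\cdots$ in which every positive pair over every $K_i$ is eventually treated. Every positive pair over $K=\bigcup K_i$ comes from some $K_i$. We claim that
\begin{equation}\label{eq:upper}
p(L(X))\leq m\qquad\text{for every finite extension }L/K.
\end{equation}
Up to a square factor and an $L$-automorphism of $L(X)$, a non-zero sum of squares is a squarefree polynomial $f$ of even degree. If $f$ is not constant, then $(L,f)$ is a positive pair. If $f$ is a constant $b$, we use the positive pair $(L,X^2+b)$ and specialize at $X=0$. This proves \eqref{eq:upper}. The last argument also shows that every positive element of $K$ is a sum of squares, so $K$ is uniquely ordered.

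\begin{proof}[Proof of Thm.~\ref{thm:main}]
Suppose $m\geq4$. Let $K_0=\QQ(c)$ with $c$ transcendental and positive. Let $Q$ be the quadric of $(j+2)\one\perp\langle c\rangle$, which has dimension $j+1$. We show by induction that $\pi$ is anisotropic over $K_i(Q)$ for every field $K_i$ of the tower.

This holds for $i=0$, because $K_0(Q)$ is purely transcendental over $\QQ$. Assume it holds for $i$, and let $(L,f)$ be the pair treated next. By Prop.~\ref{prop:step}(3) we need only show that $W_j(f)$ is even over $K_i(Q)$. For $j=-1$ there is nothing to prove. For $j\geq0$, the subform $(j+2)\one$ of $\pi$ is anisotropic over $K_i(Q)$, so $i_1(Q_{K_i})=1$. The scheme $W_j(f)$ is even over $K_i$ and has dimension $j<\dim Q$. So Thm.~\ref{thm:KM}(1) applies.

Hence $\pi$ is anisotropic over $K(Q)$, where $-c$ is a sum of $j+2$ squares. Since $(j+2)+(m-2)=2s$, the positive element $c$ is not a sum of $m-2$ squares in $K$. With Cassels' theorem and \eqref{eq:upper} we get
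\[
m\leq p(K)+1\leq p(K(X))\leq m.
\]
The other equalities follow from \eqref{eq:sup} and \eqref{eq:upper}.

For $m=2$ take $K=\mathbf R$. For $m=3$, we treat a positive pair by adjoining the function field of the $K$-variety of solutions of $g_1^2+g_2^2+g_3^2=f$ in binary forms of degree $e$ over $L$. As $f$ is squarefree, solutions have no common zero. So this variety is smooth by $(*)$, and it has a real point as before. Geometrically it is a product of varieties $\{uu'=f+y^2\}$. On these $u\neq0$, since $-f$ is not a square. Sending a solution to $(D,y|_D)$ with $D=\operatorname{div}u$ gives a locally trivial fibration with fibre $\mathbf G_m\times\mathbf A^1$. Its base is open in the $e$-th symmetric power of the smooth connected curve $y^2=-f$. So the variety is geometrically integral. Starting from $\QQ$, we obtain a uniquely ordered field $K$ which satisfies \eqref{eq:upper} and is regular over $\QQ$. Then $2$ is not a square in $K$, so $p(K)\geq2$, and we conclude as above.
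\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:jump}]
Now $s+2\leq m\leq2s-1$, so $1\leq j\leq s-2$. Let $K_0=\QQ(a,b)$ be purely transcendental, ordered so that $a>2b>0$. We build a tower with two kinds of steps. Pairs $(K_i,f)$ are treated with $m$ squares, and arbitrary positive pairs with $m+1$ squares. Both kinds use the same $s$, $\pi$ and $P$. The argument for \eqref{eq:upper} shows that the union $K$ is uniquely ordered and satisfies
\begin{equation}\label{eq:upper2}
p(K(X))\leq m,\qquad p(L'(X))\leq m+1\quad\text{for all finite }L'/K.
\end{equation}

Put $L_i=K_i(\sqrt2)$. This is a quadratic extension inside the real closure of $K_i$. Let $c=a+b\sqrt2$ and $c'=a-b\sqrt2$, and let $Q,Q'$ be the quadrics of $(j+1)\one\perp\langle c\rangle$ and $(j+1)\one\perp\langle c'\rangle$. They have dimension $j$. We show by induction that
\begin{equation}\label{eq:inv}
\pi\text{ and }Q'\text{ are anisotropic over }F_i:=L_i(Q).
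\end{equation}
The field $F_0$ is purely transcendental over $\QQ(\sqrt2)(c')$, so it has an ordering with $c'>0$. This settles $i=0$. Assume \eqref{eq:inv} for $i$. As before it implies $i_1(Q_{L_i})=1$.

Since $\dim Q'<s-1$, the quadric $Q'$ is anisotropic over $F_i(P)$ by Thm.~\ref{thm:KM}(1). By Prop.~\ref{prop:step}(2) it is anisotropic over $F_{i+1}(P)$, hence over $F_{i+1}$.

For $\pi$ we check the hypothesis of Prop.~\ref{prop:step}(3). In a step with $m+1$ squares, the scheme $W_{j-1}(f)$ is even over $L_i$ and has smaller dimension than $Q$. So it is even over $F_i$.

In a step with $m$ squares we have $f\in K_i[X]$. The variety $W=W_j(f)$ is smooth and geometrically integral over $K_i$, because $f$ is squarefree and non-constant. It is even over $L_i$. Suppose it is not even over $F_i$. By Thm.~\ref{thm:KM}(2), $Q$ is isotropic over $L_i(W)$. Applying the automorphism $\sqrt2\mapsto-\sqrt2$ of this field, we get a rational map $W_{L_i}\dashrightarrow Q'$. Now $W$ has a point in an odd degree extension of $F_i$. By Nishimura's lemma, a rational map from a smooth variety with a rational point to a proper variety yields a rational point of the target. So $Q'$ is not even over $F_i$, contrary to \eqref{eq:inv}. This completes the induction.

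The field $L=K(\sqrt2)$ has exactly two orderings, and $c$ is positive in both. So $c$ is a sum of squares in $L$. It is not a sum of $m-1$ squares, since $\pi$ is anisotropic over $L(Q)$ and $(j+1)+(m-1)=2s$. Thus $p(L)\geq m$, and $p(L(X))\geq m+1$ by Cassels' theorem. As $L$ is the residue field of a discrete valuation of $K(X)$, we have $p(K(X))\geq p(L)$ \cite[Prop.~4.3]{BGV}. The theorem now follows from \eqref{eq:upper2} and \eqref{eq:sup}.
\end{proof}

\begin{remark}
(The values $2^n+1$) For $m=2^n+1$ the last proof would need Thm.~\ref{thm:tool} with $k=1$. Our argument requires $k\geq2$, and we make no claim about question (2) for these values.
\end{remark}

\section{Appendix: Anisotropy over the field of a generic representation}\label{sec:appendix}

We prove Thm.~\ref{thm:tool}, using only \S\S\ref{sec:quadrics}--\ref{sec:V}. Keep the notation of \S\ref{sec:V} and assume that $W$ is even. Since $\dim W=j\leq s-2$, Lemma~\ref{lem:small} shows that $W$ is even over $E$ and over $F(V)$. The same holds for the quadric of $\psi$ and for every closed subset of $P$ other than $P$.

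\subsection{A parity invariant}

Given $\xi\in\CH^{s-1}(V_E)$, lift it to $\CH^{s-1}(P\times V)$ and push the lift forward to $\CH^0(V)=\ZZ$. Two lifts differ by a cycle on $P_1\times V$ with $P_1\subsetneq P$ closed. Such a cycle has even degree over $V$, because $P_1$ is even over $F(V)$. We obtain a homomorphism
\[
\delta\colon\CH^{s-1}(V_E)\longrightarrow\ZZ/2.
\]
If $\pi$ is isotropic over $F(V)$, then it is hyperbolic there, so $P$ has an $F(V)$-point. The closure of this point in $P\times V$ has degree one over $V$. It therefore suffices to prove that $\delta=0$.

\subsection{Solutions on finite subschemes}

Let $\mathcal X$ be the open part $g\neq0$ of the quadric bundle
\[
\{\varphi(g)=fz^2\}\subseteq\PP(\OO_C^m\oplus\OO_C(-N)).
\]
It is smooth over $C$ of relative dimension $m-1$. A point of $V$ gives a section of $\mathcal X\to C$ with $z=1$. A point of the projective quadric of $\varphi$ gives a constant section with $z=0$.

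Let $\mathcal D\subseteq H_h\times C$ be the universal divisor, and let $S_h$ be the Weil restriction of $\mathcal X\times_C\mathcal D$ along $\mathcal D\to H_h$. It parametrizes pairs $(D,w)$, where $w$ is a section of $\mathcal X$ over $D$. It is a smooth scheme over $H_h$ \cite[\S7.6]{BLR}, of total dimension $hm$. Restricting sections to divisors gives $F$-morphisms
\[
\ev\colon V\times H_h\longrightarrow S_h,\qquad\gamma\colon P\times H_h\longrightarrow S_h.
\]

On the open part of $S_{h,E}$ where $z$ is invertible we normalize $z=1$. There the closed subscheme $u=0$ is open in a vector bundle of rank $hk$ over $Y_h$, with fibre coordinate $u'$. For an integral closed subscheme $\zeta\subseteq Y_h$, let $Z_\zeta\subseteq S_{h,E}$ be the closure of its preimage. It is integral of dimension $\dim\zeta+hk$, and $u=0$ on it. Put
\[
\xi_\zeta=\pr_{V*}\ev^*[Z_\zeta]\in\CH(V_E).
\]

\begin{lemma}\label{lem:generators}
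The group $\CH^{s-1}(V_E)$ is generated by the classes $\xi_\zeta$ with $1\leq h\leq2s-2$ and $\dim\zeta=(h-1)(s-1)$.
\end{lemma}

\begin{proof}
By Prop.~\ref{prop:strata}(1), the Chow group of $V_h$ in dimension $\dim V-(s-1)$ is generated by the preimages of the $\zeta$ of dimension $(h-1)(s-1)$. For $h=0$ there are none. As a scheme, $\ev^{-1}(Z_\zeta)=I_h\times_{Y_h}\zeta$. Its intersection with $V_h$ is empty or integral of the expected dimension. So the refined class $\pr_{V*}\ev^![Z_\zeta]$ on $\Sigma_h$ restricts to the class of this preimage on $\Sigma_h\setminus\Sigma_{h+1}$. Now use the localization sequences and descending induction on $h$, starting from Prop.~\ref{prop:strata}(2).
\end{proof}

For $h=1$, the scheme $Y_1$ is open in $W_E$. So $\xi_\zeta$ is a combination of pushforwards of varieties $Y$ which map to $W$. If $\delta$ were non-zero on one of these, then $E(Y)$ would be an extension of $F(V)$ of odd degree. This is impossible, since $W$ is even over $F(V)$.

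From now on fix $h$ with $2\leq h\leq2s-2$, and fix $\zeta$ as in the lemma. Write $H=H_h$, $S=S_h$ and $Z=Z_\zeta$. Let $T$ be the closure of $Z$ in $P\times S$. It has dimension $h(s-1)+hk=h(m-1)$, so
\[
\eta:=\pr_{S*}[T]\in\CH^h(S).
\]
A section $\sigma$ of $\mathcal X\to C$ over an algebraic closure $\bar E$ of $E$ induces a section $\sigma^{[h]}$ of $S_{\bar E}\to H_{\bar E}$. Put
\[
d(\sigma)=\deg\,(\sigma^{[h]})^*\eta\in\ZZ.
\]
Since $H$ is proper, $d$ is constant in families of sections parametrized by a smooth connected variety.

The class $\pr_{P\times V*}(\mathrm{id}\times\ev)^*[T]$ is a lift of $\xi_\zeta$. Its pushforward to $V$ is $\pr_{V*}\ev^*\eta$. Therefore
\begin{equation}\label{eq:delta}
\delta(\xi_\zeta)\equiv d(g)\pmod2\qquad\text{for every }g\in V(\bar E).
\end{equation}

\subsection{Passing to constant sections}

\begin{lemma}\label{lem:periodic}
We have $d(g)\equiv d(v)\pmod 2$ for all $g\in V(\bar E)$ and $v\in P(\bar E)$.
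\end{lemma}

\begin{proof}
We work over $\bar E$. Let $\Lambda$ be the line on the quadric of $\varphi$ with coordinates $(u_1:u_2)$, all other coordinates being zero. Then $\Lambda\times C\subseteq\mathcal X$. For $a\geq0$ let $\sigma_a$ be the section $(X_0^a:X_1^a)$ of $\Lambda\times C$, where $X_0,X_1$ are the coordinates on each line of $C$.

Take $u=(X_0^N,X_1^N,0,\dots,0)$ and choose $u'$ with $u\cdot u'=f$. The sections given by $g=(u,t^2u',0)$ and $z=t$ form a family over $\mathbf A^1$ which joins a point of $V$ to $\sigma_N$. Both $V$ and the quadric of $\varphi$ are connected. So $d(g)=d(\sigma_N)$ and $d(v)=d(\sigma_0)$.

We claim that $d(\sigma_a)$ is a polynomial in $a$ of degree at most $h$. Let $G$ be the Quot scheme of quotients of $\OO_C^2$ of length $h$. It is smooth and projective of dimension $2h$. Let
\[
0\longrightarrow\mathcal K\longrightarrow\OO^2\longrightarrow\mathcal B\longrightarrow0
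\]
be the universal sequence on $G\times C$. The subscheme of $S$ where $w$ takes values in $\Lambda\times C$ is the open part of $G$ where the quotient is cyclic. It contains the images of all $\sigma_a^{[h]}$. We restrict $\eta$ to it and extend to a class in $\CH^h(G)$.

For each line $C_i$ of $C$, write $\ch(\mathcal B|_{G\times C_i})=\beta_i+\beta_i'\omega$, with $\omega$ the class of a point of $C_i$. On each connected component of $G$, the homogeneous parts of the $\beta_i$ and $\beta_i'$ generate the rational Chow ring. This follows from the diagonal argument of \cite{St,ES}, which we recall. The diagonal of $G\times G$ is the zero scheme of the natural section of the bundle $\pr_{*}\mathcal Hom(\mathcal K_1,\mathcal B_2)$ of rank $2h$. By Grothendieck--Riemann--Roch its class has the form $\sum\alpha_l\times\alpha_l'$, with $\alpha_l,\alpha_l'$ polynomials in the stated generators. Then any class $x$ equals $\sum\deg(x\alpha_l)\alpha_l'$.

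The pullback of $\mathcal B$ along $\sigma_a^{[h]}$ is $\OO_{\mathcal D}\otimes\OO_C(a)$, with Chern character $(1+a\omega)\ch(\OO_{\mathcal D})$. So each generator pulls back to a polynomial of degree at most one in $a$. Those of codimension zero do not depend on $a$, as $\OO_{\mathcal D}$ has rank zero. A monomial of codimension $h$ has at most $h$ factors of positive codimension, and the claim follows.

The polynomial takes integer values at all $a\geq0$. So $d(\sigma_a)=\sum_{i=0}^hn_i\binom ai$ with $n_i\in\ZZ$. As $N$ is a power of two and $h<N$, the numbers $\binom Ni$ are even for $1\leq i\leq h$.
\end{proof}

Consider the correspondence
\[
\alpha=\pr_{P\times P*}(\mathrm{id}\times\gamma)^*[T]\in\CH_{s-1}(P\times P).
\]
Its degree over the second factor is $d(v)$. Its degree over the first factor can be computed at the generic point, and equals $\deg\gamma_E^*[Z]$. By Thm.~\ref{thm:KM}(3), Lemma~\ref{lem:periodic} and \eqref{eq:delta},
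\begin{equation}\label{eq:transpose}
\delta(\xi_\zeta)\equiv\deg\gamma_E^*[Z]\pmod2.
\end{equation}

\subsection{The excess bundle}

\begin{lemma}\label{lem:excess}
The degree of $\gamma_E^*[Z]$ is even.
\end{lemma}

\begin{proof}
We work over $E$. We show that the refined class $\gamma^![Z]$ on the proper scheme $\gamma^{-1}(Z)$ is a combination of closed points of even degree.

The subspace $\{u=y=0\}$ in \eqref{eq:coords} is totally isotropic of dimension $k$. It meets the space of $\varphi_0$ in dimension at least $k+(s+1)-m=1$. The dimension is exactly one, since $i_1(P)=1$. So $P$ has a single point $v_0$ with $u=y=0$, and it is rational. Renumber the hyperbolic planes so that $u_1'(v_0)\neq0$.

On $\gamma^{-1}(Z)$ we have $u=0$. On its closed part $u_1'=0$ we therefore have $y\neq0$ and $\psi(y)=0$. This part maps to the quadric of $\psi$, so it is even. By the localization sequence we may restrict to the open part $u_1'\neq0$.

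In the chart $u_1'=1$, the equation of $\mathcal X$ determines $u_1$. So this chart is a vector bundle over $C$, with coordinates $u_2,\dots,u_k$, $u_2',\dots,u_k'$, $y$ and $z$. Its Weil restriction is an open subscheme $S'\subseteq S$ which is a vector bundle over $H$. Since $k\geq2$, the coordinate $u_2$ gives a surjection of vector bundles
\[
S'\longrightarrow\mathcal R:=(\pr_{H*}\OO_{\mathcal D})/\OO_H,
\]
where $\mathcal R$ has rank $h-1\geq1$. Let $S''$ be the kernel, that is, the locus where $u_2$ is constant on $D$.

Put $Z'=Z\cap S'$, which we may assume non-empty, and $P'=P\cap\{u_1'\neq0\}$. Then $Z'\subseteq S''$, because $u_2=0$ on $Z$. The restriction of $\gamma$ factors through a morphism $\gamma''\colon P'\times H\to S''$, because it comes from constant sections. Hence
\begin{equation}\label{eq:excess}
\gamma^![Z']=\gamma''^{\,!}\bigl(c_{h-1}(\mathcal R)\cap[Z']\bigr).
\end{equation}
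Let $H'$ be the connected component of $H$ over which $Z$ lies. There are two cases.

Suppose the divisors in $H'$ meet at least two geometric components of $C$. A generator of the $F$-algebra $A$ takes different values on different geometric components. So it defines a nowhere vanishing section of $\mathcal R$ on $H'$, and \eqref{eq:excess} is zero.

Otherwise $H'=\PP^h_{E'}$ for a field factor $E'$ of $A\otimes E$. Then $c_{h-1}(\mathcal R)$ is an integer multiple of $\theta^{h-1}$, where $\theta$ is the class of the hyperplane $\{D\ni x\}$ for any $x\in\PP^1(E')$. A non-empty subvariety of $Z'$ lies over at most $h$ of these hyperplanes. So for general $x$ the hyperplane cuts out a divisor on $Z'$, and no component $Y$ of this divisor lies in the locus where $z$ fails to be invertible. Each $Y$ then has a rational map
\[
Y\dashrightarrow W,\qquad(D,w)\longmapsto\bigl(x,\,(y(x):z(x))\bigr).
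\]
Let $\tilde Y$ be the closure of its graph. It is proper and birational over $Y$. Thus $\theta^{h-2}\cap\gamma''^{\,!}[Y]$ is the pushforward of a zero-cycle on $\tilde Y\times_{S''}(P'\times H)$. This scheme maps to $W$, so it is even. The class \eqref{eq:excess} is an integral combination of such classes, which proves the lemma.
\end{proof}

By \eqref{eq:transpose} and Lemma~\ref{lem:excess}, $\delta$ vanishes on the generators with $h\geq2$. We have already treated $h=1$. So $\delta=0$ by Lemma~\ref{lem:generators}, and Thm.~\ref{thm:tool} follows.\qed

\end{document}
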